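\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Poincar\'e and Log-Sobolev Inequalities for Matrix Models without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the smooth potentials, uniformly convex at infinity, for which $\beta$-ensembles and one matrix models satisfy the Poincar\'e and Log-Sobolev inequalities uniformly in the dimension. We also identify the limit of the spectral gap of the eigenvalues.
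\end{abstract}

\maketitle

\section{Introduction}

If a probability measure $e^{-\Psi}dx$ on $\R^{d}$ satisfies $\Psi''\ge\kappa>0$, then the theorems of Brascamp--Lieb \cite{BL} and Bakry--\'Emery \cite{BE} give
\begin{equation}\label{e:BE}
\kappa\Var(f)\le\int|\nabla f|^{2}e^{-\Psi}dx,\qquad \kappa\Ent(f^{2})\le2\int|\nabla f|^{2}e^{-\Psi}dx,
\end{equation}
where $\Ent(g)=\E[g\log g]-\E[g]\log\E[g]$. The dimension does not enter these bounds, which makes them useful for random matrices. Consider the $\beta$-ensemble
\begin{equation}\label{e:P}
P_{N}(dx)=\frac1{Z_{N}(V)}\prod_{i<j}(x_{j}-x_{i})^{\beta}\,e^{-\frac{\beta N}{2}\sum_{i}V(x_{i})}dx,\qquad x_{1}<\dots<x_{N},
\end{equation}
and let $\lambda_{N}\ge\rho_{N}$ be the best constants in
\begin{equation}\label{e:const}
\lambda_{N}\Var_{P_{N}}(f)\le\D(f),\qquad\rho_{N}\Ent_{P_{N}}(f^{2})\le2\D(f),\qquad\D(f):=\frac{2}{\beta N}\int|\nabla f|^{2}dP_{N}.
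\end{equation}
Thus $\lambda_{N}$ is the spectral gap of the Dyson Brownian motion in the potential $V$. If $V''\ge\kappa>0$, both constants are at least $\kappa$, with equality for quadratic $V$; see Chafa\"i--Lehec \cite{CL}. In the limit one obtains the free Log-Sobolev and Poincar\'e inequalities \cite{Bi,LP}.

Much less is known when $V$ is not convex. A bounded perturbation of $V$ costs a factor $e^{CN^{2}}$ in the Holley--Stroock argument, and some restriction is certainly needed: Biane and Speicher \cite{BS} showed that in a deep double well the limiting free diffusion may fail to reach equilibrium. The test case is
\begin{equation}\label{e:quartic}
V(x)=x^{4}/4+cx^{2}/2.
\end{equation}
For $-2\le c<0$, convergence of the free diffusion was conjectured in \cite{LLX} and proved, without a rate, by Donati-Martin, Groux and Ma\"ida \cite{DGM}. For general potentials, Ma\"ida and Maurel-Segala \cite{MM} proved a free transportation inequality for $W_{1}$. Closest to our subject, Bourgade, Erd\H{o}s and Yau \cite{BEY} constructed, for regular one-cut potentials, a convexified measure with the same local statistics as $P_{N}$. Their Log-Sobolev inequality is for the modified measure. The recent uniform inequalities for nonconvex or singular systems in \cite{BBD,BM,GLNW,Mo,Ro} concern pair interactions of strength $1/N$, which here would mean $\beta$ of order $1/N$. For fixed $\beta$, the question of which potentials satisfy \eqref{e:const} uniformly in $N$ has, to our knowledge, remained open, even within the family \eqref{e:quartic}.

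Our first purpose is to answer this question for smooth potentials which are uniformly convex at infinity. Let $\mu_{V}$ be the equilibrium measure and $S$ its support. We call $V$ \emph{convex on average} if $S$ is an interval and, with $\sigma$ the arcsine law on $S$,
\begin{equation}\label{e:h}
h(x):=\int\frac{V'(x)-V'(y)}{x-y}\,\sigma(dy)>0\quad\text{for every }x\in\R.
\end{equation}
For polynomials, this condition goes back to Johansson's work on fluctuations \cite{J}. Theorem~\ref{t:main} states that, for every $\beta>0$,
\[
\inf_{N}\rho_{N}>0\iff\limsup_{N\to\infty}\lambda_{N}>0\iff V\text{ is convex on average}.
\]
For \eqref{e:quartic} this means exactly $c>-2$. Moreover, under this condition $\lambda_{N}$ converges to the bottom of the spectrum of the operator
\[
\mathcal{K}_{V}v(x)=2\,p.v.\int\frac{v(x)-v(y)}{(x-y)^{2}}\,\mu_{V}(dy)+V''(x)v(x)
\]
on $L^{2}(\mu_{V})$, a number which does not depend on $\beta$. Our second purpose is to pass from eigenvalues to matrices. Theorem~\ref{t:matrix} gives the same characterization for arbitrary functions of a real symmetric or Hermitian matrix.

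The main idea comes from Houdr\'e and Popescu \cite{HP}. In proving the free Brascamp--Lieb inequality for convex $V$, they factor $\mathcal{K}_{V}$ into multiplication by the density of $\mu_{V}$ followed by an operator which does not involve $V$. We use this factorization as a source of curvature. It shows that $\mathcal{K}_{V}$ is strictly positive as soon as $h>0$ on $S$, whatever the sign of $V''$. Since $\mathcal{K}_{V}$ is the limit of the Hessian of the Hamiltonian, $P_{N}$ is uniformly log-concave near its typical configurations. The second ingredient is an inequality which confines functions of moderate energy to these configurations. This is where the positivity of $h$ outside $S$ is used.

Here is the plan. Section~\ref{s:pre} fixes the notation and studies stationary measures. Section~\ref{s:op} deals with $\mathcal{K}_{V}$ and its relation to the Hessian. Section~\ref{s:conf} proves the confinement inequality. The characterization and two consequences are in Section~\ref{s:main}, and matrices are treated in Section~\ref{s:mat}.

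\section{Preliminaries}\label{s:pre}

\subsection{Ensembles and functional inequalities}

Throughout, $\beta>0$ is fixed and
\begin{equation}\label{e:V}
V\in C^{\infty}(\R),\qquad\liminf_{|x|\to\infty}V''(x)>0.
\end{equation}
Every confining polynomial is allowed. The letters $c,C$ denote positive constants independent of $N$ and of the function $f$, and in \eqref{e:const} $f$ ranges over bounded Lipschitz functions. We write $\nu(g)=\int g\,d\nu$ and
\[
n=\frac{\beta N}{2},\qquad L=\frac1N\sum_{i}\delta_{x_{i}},\qquad\partial\psi(x,y)=\frac{\psi(x)-\psi(y)}{x-y}.
\]
On the convex set $\Delta_{N}=\{x_{1}<\dots<x_{N}\}$, the density of $P_{N}$ is proportional to $e^{-n\cU}$, where
\[
\cU(x)=\sum_{i}V(x_{i})-\frac2N\sum_{i<j}\log(x_{j}-x_{i}).
\]

We use the following standard facts \cite{BoL,BGL}. The inequalities \eqref{e:BE} hold on any open convex set on which $\Psi-\kappa|x|^{2}/2$ is convex. Since $V$ is a bounded perturbation of a uniformly convex function, it follows that $\rho_{N}>0$ for each $N$. Rothaus' inequality $\Ent(f^{2})\le\Ent((f-\E f)^{2})+2\Var(f)$ shows that a uniform Poincar\'e inequality, together with the defective inequality
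\begin{equation}\label{e:def}
\Ent(f^{2})\le C\D(f)+C\,\E[f^{2}],
\end{equation}
implies a uniform Log-Sobolev inequality. Finally, if $f_{0},f_{1}$ are nonzero and $f_{0}f_{1}=0$, then testing a linear combination with mean zero gives
\begin{equation}\label{e:two}
\lambda_{N}\le\max_{j=0,1}\D(f_{j})/\E[f_{j}^{2}].
\end{equation}

For a probability measure $\nu$ on $\R$ and a function $\psi$, set
\[
A_{\nu}(\psi)=\nu(V'\psi)-\iint\partial\psi\,d\nu\,d\nu,\qquad Y_{\psi}=A_{L}(\psi)-\frac{2/\beta-1}{N}L(\psi'),\qquad D_{\psi}=\sum_{i}\psi(x_{i})\frac{\partial}{\partial x_{i}}.
\]
One has $D_{\psi}\cU=NA_{L}(\psi)+L(\psi')$. The density of $P_{N}$ vanishes on $\partial\Delta_{N}$, and its gradient is integrable against polynomials. Integration by parts therefore gives the loop equation
\begin{equation}\label{e:loop}
\E[FY_{\psi}]=\frac1{nN}\E[D_{\psi}F]
\end{equation}
for bounded Lipschitz $F$ and for $\psi\in C^{1}$ with bounded derivative.

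\subsection{Logarithmic potentials}

The measure $\mu_{V}$ is the unique minimizer of
\[
E_{V}(\mu)=\mu(V)-\iint\log|x-y|\,\mu(dx)\mu(dy).
\]
It has compact support $S$. It is characterized by the existence of a constant $C_{V}$ such that
\[
\zeta(x):=V(x)-2\int\log|x-y|\,\mu_{V}(dy)-C_{V}
\]
is nonnegative and vanishes on $S$; see \cite{ST}. By \cite[Theorem 2.6.1]{AGZ}, $(nN)^{-1}\log Z_{N}(V)\to-E_{V}(\mu_{V})$, and for every weak neighborhood $\cO$ of $\mu_{V}$ and all large $N$,
\begin{equation}\label{e:LDP}
P_{N}(L\notin\cO)\le e^{-cN^{2}}.
\end{equation}

When $S$ is an interval, we normalize it to be $[-2,2]$. This affine change multiplies $\lambda_{N}$, $\rho_{N}$, $h$ and $\mathcal{K}_{V}$ by the same positive factor. The classical solution of the one-cut problem \cite{ST,J} then reads
\begin{equation}\label{e:onecut}
\mu_{V}(dx)=\frac{h(x)\sqrt{4-x^{2}}}{2\pi}dx\ \text{ on }[-2,2],\qquad\zeta'(x)=\sgn(x)h(x)\sqrt{x^{2}-4}\ \text{ for }|x|>2.
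\end{equation}
So convexity on average says that the density is nondegenerate and that $\zeta$ has no critical point outside $S$. In that case we define $-2=\gamma_{0}<\dots<\gamma_{N}=2$ by $\mu_{V}([-2,\gamma_{i}])=i/N$, and put $\gamma=(\gamma_{1},\dots,\gamma_{N})$.

\subsection{Stationary measures}

Call a probability measure $\nu$ \emph{stationary} if $A_{\nu}(\psi)=0$ for all $\psi\in C_{c}^{\infty}(\R)$. Differentiating $E_{V}$ along $x\mapsto x+t\psi(x)$ shows that $\mu_{V}$ is stationary. We write $H\nu(x)=2\,p.v.\int\nu(dy)/(x-y)$.

The first part of the next statement is the familiar quadratic equation of \cite{DKM}. The second rests on the maximum principle for distribution functions, which is used for the corresponding evolution equation in \cite{BKM,BDLL}.

\begin{proposition}\label{p:stat}
Let $\nu$ be stationary.
\begin{enumerate}
\item The function $q_{\nu}(x)=V'(x)^{2}-4\int\partial V'(x,y)\,\nu(dy)$ is smooth, $\nu$ has density $\sqrt{(q_{\nu})_{-}}/2\pi$, and $(V'-H\nu)^{2}=(q_{\nu})_{+}$. In particular, $H\nu=V'$ on the support of $\nu$.
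\item If $V$ is convex on average, then $\nu=\mu_{V}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $\psi(x)=x\chi(x/R)$, with $\chi$ a cutoff function. These functions are uniformly Lipschitz and $xV'(x)$ is bounded below, so Fatou's lemma gives $\nu(|xV'|)<\infty$. It follows that $q_{\nu}$ is smooth and, by dominated convergence, that $A_{\nu}(\psi)=0$ for $\psi(y)=1/(z-y)$, where $z=x+i\eta$ and $\eta>0$. In terms of $G(z)=\int\nu(dy)/(z-y)$, this says
\[
(2G(z)-V'(x))^{2}=V'(x)^{2}-4\int\frac{V'(x)-V'(y)}{z-y}\,\nu(dy).
\]
The integrand is dominated by $|\partial V'(x,y)|$. Hence $G$ is locally bounded up to the real axis, $\nu$ has a locally bounded density, and the right-hand side tends to $q_{\nu}(x)$ as $\eta\to0$. Stieltjes inversion gives the density. It is locally H\"older continuous, so $2\operatorname{Re}G(x+i0)=H\nu(x)$ for every $x$, and the last formula follows.

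(2) The function $F(x)=(\mu_{V}-\nu)((-\infty,x])$ is locally $C^{1,1/2}$ and vanishes at $\pm\infty$. Suppose its maximum is positive, and let $x_{0}$ be the largest point where it is attained. Then $x_{0}>-2$, so $\zeta'(x_{0})\ge0$ by \eqref{e:onecut}. Also, $x_{0}$ lies in the support of $\nu$, since otherwise $F$ would be nondecreasing near $x_{0}$. By (1) and an integration by parts,
\[
-\zeta'(x_{0})=H\mu_{V}(x_{0})-H\nu(x_{0})=2\int\frac{F(x_{0})-F(y)}{(x_{0}-y)^{2}}\,dy>0,
\]
a contradiction. A negative minimum is excluded by reflection.
\end{proof}

From now on, $q=q_{\mu_{V}}$ and $m=\sqrt{q_{-}}/2\pi$ is the density of $\mu_{V}$. Note that $q=(\zeta')^{2}$ outside $S$, and that $q=h^{2}(x^{2}-4)$ when $S=[-2,2]$.

\section{The Main Operator}\label{s:op}

The quadratic form of $\mathcal{K}_{V}$ is $Q=Q_{\mu_{V}}$, where
\[
Q_{\nu}(v)=\iint(\partial v)^{2}d\nu\,d\nu+\nu(V''v^{2}).
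\]
We define
\[
\lambda_{V}=\inf\{Q(v):v\in C_{c}^{\infty}(\R),\ \mu_{V}(v^{2})=1\}.
\]
For $\epsilon>0$, let $Q^{\epsilon}$ be the bounded form on $L^{2}(\mu_{V})$ obtained from $Q$ by replacing $(x-y)^{-2}$ with $(|x-y|+\epsilon)^{-2}$. Identity \eqref{e:fact} below is the factorization of \cite{HP}, written for quadratic forms.

\begin{proposition}\label{p:K}
\begin{enumerate}
\item If $v\in C_{c}^{\infty}(\{m>0\})$ and $g=vm$, then
\begin{equation}\label{e:fact}
Q(v)=\iint_{\R^{2}}(\partial g)^{2}\,dx\,dy.
\end{equation}
\item If $V$ is convex on average, then $\lambda_{V}>0$. Moreover, for every $\kappa<\lambda_{V}$ there is $\epsilon>0$ such that $Q^{\epsilon}(v)\ge\kappa\mu_{V}(v^{2})$ on $L^{2}(\mu_{V})$.
\item If $q=q'=q''=0$ at some point of $S$, then $\lambda_{V}\le0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On $\{m>0\}$ the density is smooth, and differentiating $H\mu_{V}=V'$ gives
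\[
V''(x)=2\,p.v.\int_{\R}\frac{m(x)-m(y)}{(x-y)^{2}}\,dy.
\]
Thus $\mu_{V}(V''v^{2})=\iint\partial m\,\partial(mv^{2})\,dx\,dy$. It remains to integrate the algebraic identity
\[
(\partial g)^{2}=m(x)m(y)(\partial v)^{2}+\partial m\,\partial(mv^{2}).
\]

(2) Let $M(v)=\iint(\partial v)^{2}d\mu_{V}d\mu_{V}$ and $\mathcal{F}=\{v\in L^{2}(\mu_{V}):M(v)<\infty\}$. We first check that $C_{c}^{\infty}(-2,2)$ is dense in $\mathcal{F}$ for the norm $(M(v)+\mu_{V}(v^{2}))^{1/2}$. By truncation, we may assume $v$ bounded. Let $\theta_{\eta}$ be the piecewise linear function equal to $1$ within distance $\eta$ of $\{-2,2\}$ and to $0$ beyond distance $2\eta$. Since $m\le C\sqrt{4-x^{2}}$, we have $M(\theta_{\eta})\le C\eta$. Hence
\[
M(v\theta_{\eta})\le2\iint\theta_{\eta}(x)^{2}(\partial v)^{2}d\mu_{V}d\mu_{V}+C\eta\|v\|_{\infty}^{2}\longrightarrow0.
\]
As $m$ is bounded below on compact subsets of $(-2,2)$, the function $v(1-\theta_{\eta})$, extended by zero, belongs to $H^{1/2}(\R)$ and can be mollified. This proves the density.

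Consequently, $Q(v)\ge\lambda_{V}\mu_{V}(v^{2})$ on $\mathcal{F}$, and $\lambda_{V}$ can be computed with $v\in C_{c}^{\infty}(-2,2)$. For such $v$, H\"older's inequality, the Sobolev inequality for functions supported in $S$, and \eqref{e:fact} give
\[
\mu_{V}(v^{2})=\int_{S}\frac{g^{2}}{m}\,dx\le\|1/m\|_{L^{3/2}(S)}\|g\|_{L^{6}}^{2}\le CQ(v).
\]
Thus $\lambda_{V}>0$.

Now suppose there are unit vectors $v_{j}$ with $Q^{1/j}(v_{j})<\kappa$. Cut $S$ into intervals of equal length $\ell$, and let $\Pi$ be the corresponding conditional expectation. Each interval has mass at least $c\ell^{3/2}$. Keeping only pairs of points in the same interval, we get, for $j\ge1/\ell$,
\[
c\,\ell^{-1/2}\mu_{V}\big((v_{j}-\Pi v_{j})^{2}\big)\le\kappa+\sup_{S}|V''|.
\]
Since $\Pi$ has finite rank and $\ell$ is arbitrarily small, a subsequence of $(v_{j})$ converges in $L^{2}(\mu_{V})$ and almost everywhere to a unit vector $v$. By Fatou's lemma, $v\in\mathcal{F}$ and $Q(v)\le\kappa<\lambda_{V}$, which is impossible.

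(3) Call the point $x_{0}$. Take $y_{j}\to x_{0}$ with $q(y_{j})<0$, put $r_{j}=|y_{j}-x_{0}|$, and let $I_{j}$ be the component of $\{q<0\}\cap(x_{0}-2r_{j},x_{0}+2r_{j})$ containing $y_{j}$. If $q$ vanishes at both ends of $I_{j}$, then $\sup_{I_{j}}|q|\le|I_{j}|^{2}\sup_{I_{j}}|q''|$. Otherwise $|I_{j}|\ge r_{j}$, while $\sup_{I_{j}}|q|=o(r_{j}^{2})$. In both cases, $\sup_{I_{j}}m=o(|I_{j}|)$. Let $g_{j}$ be a fixed smooth bump rescaled to $I_{j}$, and let $v_{j}=g_{j}/m$. By \eqref{e:fact}, $Q(v_{j})$ does not depend on $j$, whereas $\mu_{V}(v_{j}^{2})\ge c|I_{j}|/\sup_{I_{j}}m\to\infty$.
\end{proof}

For regular one-cut potentials, Lambert, Ledoux and Webb \cite{LLW} constructed linear statistics which are approximate eigenfunctions of the Dyson generator. The corresponding upper bound on the gap holds for every $V$, by the Cram\'er--Rao argument.

\begin{proposition}\label{p:upper}
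We have $\limsup_{N}\lambda_{N}\le\lambda_{V}$.
\end{proposition}

\begin{proof}
Let $\psi\in C_{c}^{\infty}(\R)$ with $\mu_{V}(\psi^{2})=1$. A direct differentiation gives
\begin{equation}\label{e:DY}
D_{\psi}Y_{\psi}=Q_{L}(\psi)+A_{L}(\psi\psi')-\frac{2/\beta-1}{N}L(\psi\psi'').
\end{equation}
Take $F=L(\phi)$ with $\phi'=\psi$. By \eqref{e:loop},
\[
\E[Y_{\psi}]=0,\qquad\E[FY_{\psi}]=\frac{\E[L(\psi^{2})]}{nN}=\D(F),\qquad\E[Y_{\psi}^{2}]=\frac{\E[D_{\psi}Y_{\psi}]}{nN}.
\]
The Cauchy--Schwarz inequality now yields $\lambda_{N}\le\D(F)/\Var(F)\le\E[D_{\psi}Y_{\psi}]/\E[L(\psi^{2})]$. This tends to $Q(\psi)$, by \eqref{e:LDP}, \eqref{e:DY} and the stationarity of $\mu_{V}$.
\end{proof}

Next, we turn the positivity of $\mathcal{K}_{V}$ into convexity at finite $N$. The idea of adding a convex penalty to $\cU$ is from \cite{BEY}. Thanks to Proposition~\ref{p:K}, our penalty can vanish near $\gamma$ and retain the sharp constant. For $\delta>0$, set
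\[
T_{\delta}(x)=\sum_{i}(|x_{i}-\gamma_{i}|-\delta)_{+}^{2}.
\]

\begin{proposition}\label{p:convex}
Let $V$ be convex on average and $0<\kappa<\lambda_{V}$. There are $\delta_{0},C>0$ and, for large $N$, functions $W\ge0$ of class $C^{1,1}$ such that $\cU+W-\kappa|x|^{2}/2$ is convex on $\Delta_{N}$ and
\begin{equation}\label{e:W}
\one_{\{W>0\}}+|\nabla W|^{2}\le CT_{\delta_{0}}.
\end{equation}
\end{proposition}

\begin{proof}
The Hessian of $\cU$ is
\[
\cU''(v,v)=\sum_{i}V''(x_{i})v_{i}^{2}+\frac1N\sum_{i\ne j}\frac{(v_{i}-v_{j})^{2}}{(x_{i}-x_{j})^{2}}.
\]
Fix $\kappa'\in(\kappa,\lambda_{V})$ and take $\epsilon$ from Proposition~\ref{p:K}(2) for $\kappa'$. Let $\omega$ be the modulus of continuity of $V''$ on $[-3,3]$. Choose $\delta\le\min(1,\epsilon/4)$ with $\omega(2\delta)+2\delta/\epsilon^{2}\le\kappa'-\kappa$, and let $N$ be so large that $\gamma_{i}-\gamma_{i-1}\le\delta$ for all $i$.

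Suppose that $I=\{i:|x_{i}-\gamma_{i}|\le\delta\}$ has at least $(1-\delta)N$ elements. Let $\tilde v$ equal $v_{i}$ on the cell $(\gamma_{i-1},\gamma_{i}]$ for $i\in I$, and $0$ on the other cells, whose total mass is at most $\delta$. If $s,t$ lie in the cells of $i,j\in I$, then $|x_{i}-s|\le2\delta$ and $|x_{i}-x_{j}|\le|s-t|+\epsilon$. The terms of $\cU''(v,v)$ with all indices in $I$ therefore sum to at least
\[
NQ^{\epsilon}(\tilde v)-N\big(\omega(2\delta)+2\delta/\epsilon^{2}\big)\mu_{V}(\tilde v^{2})\ge\kappa\sum_{i\in I}v_{i}^{2}.
\]
With $b=\kappa+\sup(V'')_{-}$, this gives
\begin{equation}\label{e:hess}
\cU''(v,v)\ge\kappa|v|^{2}-b\sum_{i\notin I}v_{i}^{2}.
\end{equation}

Put $r=\delta^{3/2}\sqrt N/2$ and $W=bT_{\delta}+b(|x-\gamma|-r)_{+}^{2}$, a sum of two convex functions. If $|x-\gamma|\le2r$, at most $\delta N$ indices lie outside $I$, and the Hessian of the first term compensates the loss in \eqref{e:hess}. If $|x-\gamma|>2r$, the Hessian of the second term is at least $b$, while $\cU''\ge\kappa-b$. So $(\cU+W)''\ge\kappa$ almost everywhere. Finally, let $\delta_{0}=\delta^{3/2}/4$. Then $W=0$ when $\max_{i}|x_{i}-\gamma_{i}|\le2\delta_{0}$, and $|x-\gamma|-r\le T_{\delta_{0}}^{1/2}$. These two facts give \eqref{e:W}.
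\end{proof}

\section{A Confinement Inequality}\label{s:conf}

The next result takes the place of the Lyapunov conditions of \cite{BBCG,CGW}, which reduce global functional inequalities to local ones. A bound on the probability of $\{T_{\delta}>0\}$ would not be enough, since a very rare set can still trap the dynamics.

\begin{proposition}\label{p:conf}
Let $V$ be convex on average and $\delta>0$. For all large $N$ and all bounded Lipschitz $f$,
\begin{equation}\label{e:conf}
\E[T_{\delta}f^{2}]\le\frac CN\big(\D(f)+\E[f^{2}]\big).
\end{equation}
\end{proposition}

\begin{proof}
Call a sequence of nonnegative functions $X$ on $\Delta_{N}$ \emph{small} if
\[
\E[Xf^{2}]\le CN^{-2}\big(\D(f)+\E[f^{2}]\big)
\]
for all large $N$ and all $f$. We must show that $T_{\delta}/N$ is small. For $R>0$, let
\[
\|A_{\nu}\|_{R}=\sup\{|A_{\nu}(\psi)|:\psi\in C_{c}^{\infty}(-R,R),\ \|\psi\|_{C^{3}}\le1\}.
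\]

\emph{Step 1: $\|A_{L}\|_{R}^{2}$ is small.} Let $\psi\in C_{c}^{\infty}(-2R,2R)$, and apply \eqref{e:loop} to $F=Y_{\psi}f^{2}$. By \eqref{e:DY}, $|D_{\psi}Y_{\psi}|\le C\|\psi\|_{C^{2}}^{2}$. Also, $|D_{\psi}f|\le\sqrt N\|\psi\|_{\infty}|\nabla f|$. Hence
\[
\E[Y_{\psi}^{2}f^{2}]\le\frac{C\|\psi\|_{C^{2}}^{2}}{nN}\E[f^{2}]+\frac12\E[Y_{\psi}^{2}f^{2}]+\frac{2\|\psi\|_{\infty}^{2}}{nN}\D(f).
\]
Since $|A_{L}(\psi)-Y_{\psi}|\le C\|\psi\|_{C^{1}}/N$, the function $A_{L}(\psi)^{2}$ is small, with constant $C\|\psi\|_{C^{2}}^{2}$. Now let $\chi\in C_{c}^{\infty}(-2R,2R)$ equal $1$ on $[-R,R]$, and put $e_{k}(x)=\chi(x)e^{i\pi kx/2R}$. Expanding in Fourier series,
\[
\|A_{L}\|_{R}^{2}\le C\sum_{k\in\mathbb{Z}}(1+k^{2})^{-3}|A_{L}(e_{k})|^{2}.
\]
As $\|e_{k}\|_{C^{2}}^{2}\le C(1+k^{2})^{2}$, the constants are summable.

\emph{Step 2: $\one_{\{L\notin\cO\}}$ is small for every weak neighborhood $\cO$ of $\mu_{V}$.} We begin with tightness. Given $\eta>0$, let $\theta$ be smooth with $\one_{\{|x|\ge R\}}\le\theta\le\one_{\{|x|\ge R/2\}}$, and put $\Phi=(L(\theta)-\eta)_{+}$. For $\psi(x)=x$, assumption \eqref{e:V} gives $Y_{\psi}\ge2cL(x^{2})-C$. On $\{\Phi>0\}$ we have $L(x^{2})\ge\eta R^{2}/4$, so $Y_{\psi}\ge1+cL(x^{2})$ there if $R=R(\eta)$ is large. Equation \eqref{e:loop} with $F=\Phi^{2}f^{2}$ gives
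\[
\E\big[\Phi^{2}f^{2}(1+cL(x^{2}))\big]\le\frac{C}{nN}\E[f^{2}]+\frac{2}{n\sqrt N}\E\big[\Phi^{2}|f||\nabla f|L(x^{2})^{1/2}\big].
\]
By Young's inequality, $\Phi^{2}$ is small. Together with Step 1, this shows that $\one_{\{L\in B_{k}\}}$ is small for each $k\ge1$, where
\[
B_{k}=\{\nu:\nu(|x|>R(1/k))>2/k\}\cup\{\nu:\|A_{\nu}\|_{k}>1/k\}.
\]
Finitely many $B_{k}$ cover the complement of $\cO$. Otherwise there would be $\nu_{k}\notin\cO\cup B_{1}\cup\dots\cup B_{k}$ for every $k$. This sequence is tight and its limit points are stationary. By Proposition~\ref{p:stat} it converges to $\mu_{V}$, a contradiction.

\emph{Step 3: for a compact interval $J$ disjoint from $S$, there are $R,C$ and a neighborhood $\cO$ of $\mu_{V}$ such that}
\begin{equation}\label{e:holder}
\nu(J)^{5}\le C\|A_{\nu}\|_{R}^{2},\qquad\nu\in\cO.
\end{equation}
We use an iteration in the manner of De Giorgi. Assume that $J\subset(2,\infty)$, the other case being symmetric. Let $d=\dist(J,S)/2$, $J_{k}=\{x:\dist(x,J)\le2^{-k}d\}$ and $t_{k}=\nu(J_{k})$, and take $R$ with $J_{0}\subset(-R,R)$. Choose smooth $\psi_{k}$ with $\one_{J_{k+1}}\le\psi_{k}\le\one_{J_{k}}$ and $\|\psi_{k}\|_{C^{j}}\le C2^{jk}$ for $j\le3$.

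By \eqref{e:onecut}, $\zeta'\ge3a$ on $J_{0}$ for some $a>0$. Given $\epsilon\in(0,1)$, we can thus choose $\cO$ so that every $\nu\in\cO$ satisfies $t_{0}\le\epsilon/4$ and
\[
V'(x)-2\int_{\R\setminus J_{0}}\frac{\nu(dy)}{x-y}\ge2a,\qquad x\in J_{1}.
\]
If $t_{j}\le\epsilon4^{-j}$ for all $j$, then $\nu(J)=0$. Otherwise there is $k\ge1$ such that this bound holds for $j\le k$ and fails for $j=k+1$.

In $A_{\nu}(\psi_{k})$, the pairs in $J_{k-1}\times J_{k-1}$ contribute at most $C2^{k}t_{k-1}^{2}$ in absolute value. The remaining terms equal
\[
\int\psi_{k}(x)\Big(V'(x)-2\int_{\R\setminus J_{k-1}}\frac{\nu(dy)}{x-y}\Big)\nu(dx).
\]
For $x\in J_{k}$ and $y\in J_{j}\setminus J_{j+1}$ with $j\le k-2$, we have $|x-y|\ge2^{-j-2}d$. So the set $J_{0}\setminus J_{k-1}$ contributes at most $C\sum_{j\le k-2}2^{j}t_{j}\le C\epsilon$ to the inner integral. For $\epsilon$ small enough, independently of $k$ and $\nu$,
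\[
A_{\nu}(\psi_{k})\ge at_{k+1}-C\epsilon^{2}8^{-k}\ge a\epsilon4^{-k-2}.
\]
Hence $\|A_{\nu}\|_{R}\ge c\,32^{-k}$, while $\nu(J)\le t_{k}\le4^{-k}$. This proves \eqref{e:holder}.

\emph{Step 4: the outliers.} Let
\[
\psi(x)=\sgn(x)\frac{s^{4}}{1+s^{3}},\quad\text{where }s=(|x|-2-\delta)_{+},\qquad\text{and}\qquad w(x)=x\psi(x).
\]
Then $0\le\psi'\le C\min(1,|\psi|^{3/4})$ and $\max(|\psi|,\psi^{2})\le w$. We claim that there are $c,C,R$ and a neighborhood $\cO$ of $\mu_{V}$ such that
\begin{equation}\label{e:drift}
A_{L}(\psi)\ge cL(w)-C\|A_{L}\|_{R}^{2}-C\one_{\{L\notin\cO\}}.
\end{equation}
For $L\notin\cO$ this follows from $V'\psi\ge cw-C$ and $\partial\psi\le C$.

For $L\in\cO$, let $B=\{|x|>2+\delta/2\}$. By \eqref{e:V} and \eqref{e:onecut}, $\zeta'(x)/x\ge4a$ on $\{|x|\ge2+\delta\}$ for some $a>0$. If $\cO$ is small enough, it follows that
\[
\psi(x)\Big(V'(x)-2\int_{\R\setminus B}\frac{L(dy)}{x-y}\Big)\ge3aw(x),\qquad|x|\ge2+\delta.
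\]
This accounts for all terms of $A_{L}(\psi)$ except the pairs in $B\times B$. Since $\partial\psi(x,y)\le C|\psi(x)|^{3/4}+C|\psi(y)|^{3/4}$, Young's inequality gives
\[
\iint_{B\times B}\partial\psi\,dL\,dL\le CL(B)\int_{B}|\psi|^{3/4}dL\le aL(w)+CL(B)^{5}.
\]
Split $B$ into $B'=\{|x|>3+\delta\}$ and two bounded intervals. The latter are covered by \eqref{e:holder}. On $B'$ we have $w\ge1$, so $CL(B')^{5}\le CL(B')^{4}L(w)\le aL(w)$ after shrinking $\cO$. This proves \eqref{e:drift}.

On the other hand, \eqref{e:loop} with $F=f^{2}$ and Young's inequality give, with the constant $c$ of \eqref{e:drift},
\[
\begin{split}
\E[A_{L}(\psi)f^{2}]&\le\frac{2}{n\sqrt N}\E\big[|f||\nabla f|L(w)^{1/2}\big]+\frac CN\E\big[L(w^{3/4})f^{2}\big]\\
&\le\frac c2\E[L(w)f^{2}]+\frac{C}{N^{2}}\D(f)+\frac{C}{N^{4}}\E[f^{2}].
\end{split}
\]
By \eqref{e:drift} and Steps 1 and 2, $L(w)$ is small.

To conclude, note that the distribution function of $\mu_{V}$ is continuous, and strictly increasing on $[-2,2]$. So there is a neighborhood $\cO'$ of $\mu_{V}$ such that, when $L\in\cO'$, the projection of each $x_{i}$ onto $[-2,2]$ is within $\delta$ of $\gamma_{i}$. In that case,
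\[
(|x_{i}-\gamma_{i}|-3\delta)_{+}^{2}\le(|x_{i}|-2-2\delta)_{+}^{2}\le Cw(x_{i}).
\]
In all cases $|x_{i}-\gamma_{i}|^{2}\le C+Cw(x_{i})$. Therefore $T_{3\delta}/N\le CL(w)+C\one_{\{L\notin\cO'\}}$ is small, and $\delta$ was arbitrary.
\end{proof}

\section{The Poincar\'e and Log-Sobolev Inequalities}\label{s:main}

For the necessity of \eqref{e:h} we use one more published result, the central limit theorem of \cite[Theorem 1]{BLS} in the regular one-cut case. If $S=[-2,2]$, $h>0$ on $S$ and $\zeta>0$ outside $S$, then $N(L-\mu_{V})(\phi)$ converges in law for each $\phi\in C_{c}^{\infty}(\R)$.

\begin{theorem}\label{t:main}
Let $\beta>0$ and let $V$ satisfy \eqref{e:V}.
\begin{enumerate}
\item If $V$ is convex on average, then $\inf_{N}\rho_{N}>0$ and $\lim_{N}\lambda_{N}=\lambda_{V}>0$.
\item Otherwise, $\lim_{N}\lambda_{N}=\lim_{N}\rho_{N}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
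Fix $0<\kappa<\lambda_{V}$ and take $W$ from Proposition~\ref{p:convex}. Let $z=\E[e^{-nW}]$ and $\hat P=z^{-1}e^{-nW}P_{N}$. This measure satisfies \eqref{e:BE} with constant $n\kappa$. By \eqref{e:W} and \eqref{e:conf} with $f=1$, we have $z\ge1-C/N$.

Given $f$, subtract a constant so that $\int f\,d\hat P=0$. Then
\[
\E[f^{2}]\le\E[f^{2}e^{-nW}]+\E[f^{2}\one_{\{W>0\}}]\le\frac1\kappa\D(f)+\frac CN\big(\D(f)+\E[f^{2}]\big).
\]
As $\Var(f)\le\E[f^{2}]$, we get $\liminf\lambda_{N}\ge\kappa$. With Proposition~\ref{p:upper}, this shows that $\lambda_{N}\to\lambda_{V}$.

Next, let $\E[f^{2}]=1$ and put $\hat f=z^{1/2}e^{nW/2}f$, so that $\hat f^{2}\hat P=f^{2}P_{N}$. Since $W\ge0$,
\[
\Ent_{P_{N}}(f^{2})+\log z\le\Ent_{\hat P}(\hat f^{2})\le\frac{2}{n\kappa}\E\Big|\nabla f+\frac n2f\nabla W\Big|^{2}\le\frac4\kappa\D(f)+\frac n\kappa\E[|\nabla W|^{2}f^{2}].
\]
By \eqref{e:W} and \eqref{e:conf}, the last term is at most $C\D(f)+C$. This is \eqref{e:def}, so $\liminf\rho_{N}>0$. It remains to recall that each $\rho_{N}$ is positive.
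\end{proof}

\begin{proof}[Proof of (2)]
It suffices to show that $\lambda_{N}\to0$. By a gap we mean a bounded component of $\R\setminus S$. If $V$ is not convex on average, one of the following three cases occurs.

\emph{Case 1: either $S=[-2,2]$ and $h$ has a zero on $S$, or $\zeta$ vanishes identically on a gap.} In the first situation, an interior zero of $h$ is at least double, because $h\ge0$ on $S$. So $q=h^{2}(x^{2}-4)$ vanishes to order at least three at any zero of $h$ in $S$. In the second situation, $q=0$ on the gap, so all its derivatives vanish at the endpoints. Propositions~\ref{p:K}(3) and~\ref{p:upper} give $\lambda_{N}\to0$.

\emph{Case 2: $\zeta>0$ on an interval $J=[x_{0}-\delta,x_{0}+\delta]$ contained in a gap.} Label the particles at random. Given the first $N-1$ of them, $y_{1},\dots,y_{N-1}$, the last one has density proportional to $e^{-n\Phi}$, where
\[
\Phi(t)=V(t)-\frac2N\sum_{j}\log\frac{|t-y_{j}|}{1+|y_{j}|}-C_{V}-2\int\log(1+|y|)\,\mu_{V}(dy).
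\]
Suppose that $N\to\infty$ and that the empirical measure of the $y_{j}$ tends to $\mu_{V}$. For every compact interval $I$ we then have $\int_{I}\Phi\to\int_{I}\zeta$ and, by upper semicontinuity of the logarithm, $\liminf\min_{I}\Phi\ge\min_{I}\zeta$. Also, $\Phi(t)\ge V(t)-2\log(1+|t|)-C$. Using Jensen's inequality on short intervals for the lower bound, we obtain
\[
\frac1n\log\int_{I}e^{-n\Phi}dt\longrightarrow-\inf_{I}\zeta
\]
for every interval $I$ with nonempty interior, bounded or not.

Hence there are $c>0$ and a neighborhood $\cO$ of $\mu_{V}$ with the following property. If $N$ is large and the empirical measure of the $y_{j}$ is in $\cO$, then the last particle falls in $J$ with probability at most $e^{-2cN}$, and on each side of $x_{0}$ with probability at least $e^{-cN}$.

By \eqref{e:LDP}, the probability that $J$ contains a particle is thus at most $2Ne^{-2cN}$. Further, for some $k$ there is probability at least $1/(2N)$ that the empirical measure of the $y_{j}$ is in $\cO$ and exactly $k$ of them lie to the left of $x_{0}$. Let $E_{l}$ be the event that exactly $l$ of the $N$ particles lie to the left of $x_{0}$. Then both $E_{k}$ and $E_{k+1}$ have probability at least $e^{-cN}/(2N)$. Apply \eqref{e:two} to the Lipschitz functions
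\[
\one_{E_{l}}\min\big(1,\min_{i}|x_{i}-x_{0}|/\delta\big),\qquad l=k,k+1.
\]
This gives $\lambda_{N}\le CNe^{-cN}$.

\emph{Case 3: $S=[-2,2]$ and $h>0$ on $S$, but $h$ has a zero outside $S$.} The set $\{h\le0\}$ is compact. After a reflection, we may assume that the largest zero $x_{0}$ of $h$ exceeds $2$. Then $\zeta'(x_{0})=0$ and $\zeta''(x_{0})\ge0$.

Choose $\delta$ with $h>0$ on $[-2-3\delta,2+3\delta]$, and put $I=[-2-2\delta,2+2\delta]$. Let $\theta\ge0$ be smooth and convex, with zero set $I$. For large $b$, the potential $\tilde V=V+b\theta$ has equilibrium measure $\mu_{V}$ and is convex on average. Denote its ensembles by $\tilde P_{N}$. By Proposition~\ref{p:conf}, $\tilde P_{N}(\max|x_{i}|>2+\delta)\to0$.

Let $\chi$ be piecewise linear, equal to $1$ on $[0,2+\delta]$ and to $0$ beyond $2+2\delta$. For $K>0$, set
\[
f_{0}=\chi\big(\max_{i\le N}|x_{i}|\big),\qquad f_{1}=\chi\big(\max_{i<N}|x_{i}|\big)\big(1-\sqrt N|x_{N}-x_{0}|/K\big)_{+}.
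\]
For large $N$ we have $f_{0}f_{1}=0$. On $I^{N}$, the measures $P_{N}$ and $\tilde P_{N}$ are proportional, so $\D(f_{0})/\E[f_{0}^{2}]\le C/N$.

To treat $f_{1}$, let $|t-x_{0}|\le\delta/2$. Let $\phi_{t}(y)$ be $\beta\log(t-y)-\beta V(y)/2$, multiplied by a fixed smooth cutoff which equals $1$ on $I$ and is supported within $\delta/4$ of $I$. Put
\[
X_{t}=\sum_{i<N}\phi_{t}(y_{i})-(N-1)\mu_{V}(\phi_{t}).
\]
For $y\in I^{N-1}$, up to a normalizing constant and a factor between $c$ and $C$, the measure $P_{N}(dy,dt)$ equals
\[
e^{-n\zeta(t)+X_{t}}\,\tilde P_{N-1}(dy)\,dt.
\]
By part (1) and Herbst's argument, $\tilde\E\,e^{\pm(X_{t}-\tilde\E X_{t})}\le C$. By part (1) again, each smooth compactly supported linear statistic has bounded variance, so the central limit theorem above shows that $N\tilde\E(L-\mu_{V})(\phi)$ is bounded for each $\phi\in C_{c}^{\infty}$. The $\phi_{t}$ form a bounded subset of $C_{c}^{\infty}$, and the Banach--Steinhaus theorem gives $|\tilde\E X_{t}|\le C$ uniformly in $t$ and $N$. Thus $\tilde\E\,e^{\pm X_{t}}\le C$. By the Cauchy--Schwarz inequality, we also have $\tilde\E[e^{X_{t}}\one_{\{\max|y_{i}|\le2+\delta\}}]\ge c$.

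For $t=x_{0}+Ks/\sqrt N$ with $|s|\le1$, Taylor's formula gives $n(\zeta(t)-\zeta(x_{0}))=as^{2}+o(1)$, where $a=\beta K^{2}\zeta''(x_{0})/4\ge0$. Therefore
\[
\limsup_{N\to\infty}\frac{\D(f_{1})}{\E[f_{1}^{2}]}\le\frac{C}{K^{2}}\,\frac{\int_{-1}^{1}e^{-as^{2}}ds}{\int_{-1/2}^{1/2}e^{-as^{2}}ds}\le\frac{2C}{K^{2}},
\]
with $C$ independent of $K$. Apply \eqref{e:two} and let $K\to\infty$.
\end{proof}

The usual assumption that $V$ is one-cut and regular is thus not sufficient. For instance, take $h(x)=(x-3)^{2}/10$ and let $V'$ be the polynomial part of $h(x)\sqrt{x^{2}-4}$. Then $S=[-2,2]$, $h>0$ on $S$ and $\zeta>0$ outside $S$, and yet $\lambda_{N}\to0$. For the symmetric double well, the threshold is the phase transition.

\begin{corollary}\label{c:quartic}
For $V(x)=x^{4}/4+cx^{2}/2$ and any $\beta>0$, each of the inequalities \eqref{e:const} holds uniformly in $N$ if and only if $c>-2$.
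\end{corollary}

\begin{proof}
It is classical that $S$ consists of two intervals for $c<-2$, and that for $c\ge-2$ it is $[-\sqrt{2u},\sqrt{2u}]$, where $u>0$ solves $3u^{2}/2+cu=2$ (see, e.g., \cite{DGM}). In the second case, $h(x)=x^{2}+u+c=x^{2}+2/u-u/2$. This is positive on $\R$ exactly when $u<2$, that is, when $c>-2$.
\end{proof}

Biane's limiting argument \cite{Bi} now gives the free Log-Sobolev inequality without convexity.

\begin{corollary}
If $V$ is convex on average, there is $\rho>0$ such that, for every probability measure $\mu$ with a smooth compactly supported density,
\[
E_{V}(\mu)-E_{V}(\mu_{V})\le\frac1{2\rho}\int(H\mu-V')^{2}d\mu.
\]
\end{corollary}

\begin{proof}
Let $u(x)=2\int\log|x-y|\,\mu(dy)$. Take a smooth cutoff $0\le\chi\le1$ equal to $1$ near the support of $\mu$ and on $\{V\le u\}$, and put $\phi=\chi(u-V)$. Then $V+\phi\ge u$, with equality near the support of $\mu$, so $\mu=\mu_{V+\phi}$. Let $f^{2}$ be the density of the ensemble with potential $V+\phi$ with respect to $P_{N}$. By \eqref{e:LDP} and the convergence of the free energy,
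\[
\frac{\Ent(f^{2})}{nN}\to E_{V}(\mu)-E_{V}(\mu_{V}),\qquad\frac{\D(f)}{nN}\to\frac14\int(\phi')^{2}d\mu.
\]
Since $\phi'=H\mu-V'$ on the support of $\mu$, we may take $\rho=\inf_{N}\rho_{N}$.
\end{proof}

\section{Matrix Models}\label{s:mat}

Let $\mathbb{P}_{N}$ be the probability measure proportional to $e^{-n\Tr V(X)}dX$ on real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. Set $\D(F)=n^{-1}\int|\nabla F|^{2}d\mathbb{P}_{N}$, with the gradient taken for the Hilbert--Schmidt norm. The functions $F$ below need not be invariant under conjugation.

\begin{theorem}\label{t:matrix}
For $V$ satisfying \eqref{e:V}, the following are equivalent.
\begin{enumerate}
\item $V$ is convex on average.
\item There is $C$ such that $\Var_{\mathbb{P}_{N}}(F)\le C\D(F)$ for all $N$ and all bounded Lipschitz $F$.
\item There is $C$ such that $\Ent_{\mathbb{P}_{N}}(F^{2})\le C\D(F)$ for all $N$ and all bounded Lipschitz $F$.
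\end{enumerate}
\end{theorem}

\begin{proof}
Write $X=U\operatorname{diag}(x)U^{*}$, where $x$ has law $P_{N}$ and $U$ is an independent Haar element of $G_{N}=SO(N)$ or $SU(N)$. Let $\nabla_{ij}F$ collect the derivatives of $F$ along $Ue^{tA}$, where $A$ runs over an orthonormal basis of the skew-adjoint matrices supported on the entries $(i,j)$ and $(j,i)$. Diagonal $A$ do not move $X$, and
\[
|\nabla F|^{2}=|\nabla_{x}F|^{2}+\Gamma(F),\qquad\Gamma(F)=\sum_{i<j}\frac{|\nabla_{ij}F|^{2}}{(x_{i}-x_{j})^{2}}.
\]
Taking functions of $x$ alone, Theorem~\ref{t:main} shows that (2) implies (1). That (3) implies (2) is standard. Assume (1). For each fixed $N$, $\mathbb{P}_{N}$ is a bounded perturbation of a uniformly log-concave measure, so we may take $N$ large.

We first prove (2). Suppose $\E F=0$ and put $f=(\E_{U}F^{2})^{1/2}$, so that $\D(f)\le\D(F)$. We have $\Var(F)=\Var(\E_{U}F)+\E\Var_{U}(F)$, and Theorem~\ref{t:main} bounds the first term by $C\D(F)$. The Ricci curvature of $G_{N}$ is at least $cN$ (see \cite{AGZ}). Hence $\Var_{U}(F)\le CN^{-1}\E_{U}\Gamma(F)$ when $\max|x_{i}|\le3$. Otherwise, $\Var_{U}(F)\le f^{2}\le4T_{1/2}f^{2}$. By \eqref{e:conf},
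\[
\Var(F)\le C\D(F)+CN^{-1}\big(\D(F)+\Var(F)\big),
\]
which gives (2).

For (3) we use \cite[Theorem 6.8.1]{BGL}. On a compact manifold of dimension $d$ and Ricci curvature at least $r>0$, with normalized volume, it gives $\Ent(g^{2})\le\frac d2\log\big(1+\frac{4}{rd}\E|\nabla g|^{2}\big)$ whenever $\E g^{2}=1$. Since $\log(1+y)\le\log t+y/t$ for $t\ge1$, it follows that for all $g$,
\begin{equation}\label{e:dim}
\Ent(g^{2})\le\frac{2}{rt}\E|\nabla g|^{2}+\frac d2(\log t)\,\E g^{2},\qquad t\ge1.
\end{equation}

Fix $x$ and relabel the eigenvalues so that $|x_{1}|\le\dots\le|x_{N}|$. Put $t_{k}=\max(1,x_{k}^{2}/9)$, so that $(x_{i}-x_{j})^{2}\le36t_{k}$ for $i,j\le k$. Let $G_{k}\subset G_{N}$ act on the first $k$ coordinates, and define $F_{k}\ge0$ by $F_{k}(U)^{2}=\int_{G_{k}}F(UR)^{2}dR$. With $l=\lceil N/2\rceil$,
\[
\Ent_{U}(F^{2})=\E_{U}\Big[F^{2}\log\frac{F^{2}}{F_{l}^{2}}\Big]+\sum_{k=l+1}^{N}\E_{U}\Big[F_{k-1}^{2}\log\frac{F_{k-1}^{2}}{F_{k}^{2}}\Big].
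\]
The first term is an average of entropies on $G_{l}$, which has dimension at most $N^{2}$ and curvature at least $cN$. We apply \eqref{e:dim} to it with $t=t_{l}$.

The term of index $k$ is an average of entropies on $G_{k}/G_{k-1}$, the unit sphere of dimension $\beta k-1$. The function $F_{k-1}$ is invariant under right multiplication by diagonal unitary matrices when $\beta=2$. So in both cases its squared spherical gradient is $2\sum_{i<k}|\nabla_{ik}F_{k-1}|^{2}$. Conjugation by $G_{k-1}$ acts isometrically on the span of the corresponding matrices $A$. By the Cauchy--Schwarz inequality, this sum is therefore at most the $G_{k-1}$-average of $2\sum_{i<k}|\nabla_{ik}F|^{2}$. We apply \eqref{e:dim} with $t=t_{k}$.

Each pair of indices is used only once, and $N\log t_{l}\le2\sum_{k\ge l}\log t_{k}$. Summing,
\[
\Ent_{U}(F^{2})\le\frac CN\E_{U}\Gamma(F)+CN\Big(\sum_{k}\log t_{k}\Big)f^{2},\qquad f^{2}=\E_{U}F^{2}.
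\]
Finally, $\sum_{k}\log t_{k}\le CT_{1/2}$ and $\Ent(F^{2})=\Ent_{P_{N}}(f^{2})+\E\Ent_{U}(F^{2})$. Theorem~\ref{t:main} and \eqref{e:conf} give the defective inequality \eqref{e:def} for $\mathbb{P}_{N}$. Together with (2), this proves (3).
\end{proof}

\section{Final Remarks}

Our proof identifies the limit of the spectral gap of the eigenvalues, but the other constants come from compactness. We have not determined the limit of $\rho_{N}$, nor the limit of the spectral gap of $\mathbb{P}_{N}$, to which the eigenvectors also contribute. We also leave open the rate at which $\lambda_{N}$ vanishes in the degenerate cases, such as $c=-2$ in \eqref{e:quartic}.

For several matrices, two of our tools are missing. The maximum principle in Proposition~\ref{p:stat} uses the order of the real line. Moreover, as observed in \cite{HP}, the independence of the potential expressed by \eqref{e:fact} does not appear to persist. Finding a replacement for condition \eqref{e:h} in that setting would therefore require a different idea.

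\end{document}
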